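\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\wt}{\widetilde}

\title{The Effros--Hahn Conjecture for Exact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a second-countable locally compact group $G$ is exact if and only if every primitive ideal of every separable reduced crossed product $A\rtimes_r G$ is induced from a stabilizer.
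\end{abstract}

\maketitle

\section{Introduction}

When a locally compact group $G$ acts on a separable $C^*$-algebra $A$, the basic way of producing representations of the crossed product is to fix a primitive ideal $P$ of $A$ and to induce from its stabilizer $G_P$. If the orbits in $\Prim A$ are locally closed, all irreducible representations arise in this way \cite{Green}. This is far from true for general actions, but Effros and Hahn \cite{EH} conjectured that for amenable transformation groups the construction still accounts for all primitive ideals. The conjecture was proved, for arbitrary separable $A$, by Sauvageot \cite{Sauvageot} and Gootman and Rosenberg \cite{GR}. Their theorem underlies most computations of primitive ideal spaces of crossed products, see \cite{Williams}, and it has been extended to amenable groupoids by Renault \cite{Renault} and Ionescu and Williams \cite{IW}.

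Without amenability the statement is false for full crossed products, as one sees from a free action of a non-abelian free group on a compact space with an invariant probability measure. The natural setting is therefore the reduced crossed product $A\rtimes_r G$. Here a failure of exactness in the sense of Kirchberg and Wassermann \cite{KW1} creates ideals that cannot be seen on any orbit, and the question is whether this is the only obstruction. Sierakowski \cite{Sierakowski} showed that it is for essentially free actions of discrete groups. Christensen and Neshveyev \cite{CN} proved that every proper ideal in the reduced $C^*$-algebra of an \'etale groupoid is contained in an induced primitive ideal, which settles the case of maximal ideals, and they classified the primitive ideals for a class of graded groupoids with essentially central isotropy. As far as we know, the question has remained open for general stabilizers, even when $G$ is discrete and $A$ is commutative. We answer it in full.

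\begin{thmx}[cf.\ Theorem \ref{thm:main}]
A second-countable locally compact group $G$ is exact if and only if, for every action of $G$ on a separable $C^*$-algebra $A$, every primitive ideal of $A\rtimes_r G$ is induced from a stabilizer.
\end{thmx}

No assumption is made on the action or on its stabilizers. The theorem applies, for instance, to all closed subgroups of almost connected groups \cite{KW2} and to all countable linear groups \cite{GHW}. The amenable case is not used in the proof.

Our strategy has a parallel in the work of Austad and Ortega \cite{AO} on $C^*$-uniqueness. They first use the uniqueness theorem of \cite{BNRSW,Armstrong} to see that a nonzero ideal is visible on the isotropy, and then study the isotropy one fiber at a time. To describe all ideals we need the first step in every quotient of $A\rtimes_r G$. This is Proposition \ref{prop:detect}, and it is where exactness enters. The difficulty is that dividing out the isotropy does not preserve exactness, since every countable group is a quotient of a free group. We therefore reverse the order: we first dilate a given representation over an amenable $G$-space, and then divide out the isotropy measurably. What remains is a hyperfinite equivalence relation.

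Several ingredients are familiar. Cutting an operator down to the isotropy is the usual method for proving uniqueness theorems \cite{AS,BNRSW}. The reduction of continuous orbits to countable ones goes back to \cite{FHM}, and Renault \cite{Renault} recognized that the relevant amenability in the Effros--Hahn problem is that of an equivalence relation. The passage of amenability to a space of ergodic components is in the spirit of \cite{Zimmer,ADR}.

Section \ref{sec:prelim} gathers the background on induced representations, exactness and Borel equivalence relations. The main theorem is stated and proved in Section \ref{sec:main}. In Section \ref{sec:examples} we apply it to transformation groups and semidirect products, and we observe that wreath products over non-exact groups answer a question of Austad and Thiel \cite{AT}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a second-countable locally compact group with a left Haar measure, and $\alpha$ is a continuous action of $G$ on a separable $C^*$-algebra $A$. We write
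\[
X=\Prim A,\qquad B=A\rtimes_r G .
\]
Ideals are closed and two-sided, and representations are nondegenerate.

\subsection{Crossed products and induced ideals}

The space $X$ is second-countable, its Borel structure is standard \cite{Effros}, and $G$ acts on it continuously with closed stabilizers. We regard $A$ and the canonical unitaries $\delta_g$, $g\in G$, as lying in $M(B)\subseteq B^{**}$. Every representation of $B$ is the integrated form $\Pi=\pi\rtimes u$ of a covariant representation, so that
\[
\Pi(f)=\int_G\pi(f(g))u_g\,dg,\qquad f\in C_c(G,A).
\]
For an ideal $J$ of $A$, let $U_J=\{P\in X: J\not\subseteq P\}$ be the corresponding open set.

\begin{prop}[\cite{Glimm,Effros}]\label{prop:pvm}
For every representation $\pi$ of $A$ on $\Hi$ there is a unique projection-valued measure $p_\pi$ on $X$ such that $p_\pi(U_J)$ is the projection onto $\overline{\pi(J)\Hi}$ for every ideal $J$. It takes values in the center of $\pi(A)''$.
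\end{prop}

By uniqueness, $p_\pi$ is compatible with passing to subrepresentations. If $(\pi,u)$ is covariant, then so is $p_\pi$, meaning that $u_gp_\pi(S)u_g^*=p_\pi(gS)$.

We use the imprimitivity theorem in the following form.

\begin{prop}[{\cite{Green}, \cite[Chapters 4 and 5]{Williams}}]\label{prop:imprim}
Let $H$ be a closed subgroup of $G$. Induction is an equivalence from the category of covariant representations $(\rho,v)$ of $(A,H)$ to that of $(A\otimes C_0(G/H),G)$. If $\rho$ acts on a separable space, then in the induced representation $A$ acts by the direct integral over $G/H$ of the representations $\rho\circ\alpha_s^{-1}$, with $s$ running through a Borel set of coset representatives, and $C_0(G/H)$ acts by diagonal operators.
\end{prop}

\begin{defn}\label{def:induced}
A primitive ideal $I$ of $B$ is \emph{induced from a stabilizer} if there are $P\in X$ and an irreducible covariant representation $(\rho,v)$ of $(A,G_P)$ with $\ker\rho=P$, such that $\Ind_{G_P}^G(\rho\rtimes v)$ factors through $B$ and has kernel $I$.
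\end{defn}

Positive functionals on $B$ are identified with their normal extensions to $B^{**}$. For an ideal $L$ of $B$, let $z_L\in B^{**}$ be its central support projection. Let $p_{\mathrm{u}}$ be the projection-valued measure on $X$ coming from the universal representation of $B$. It takes values in $B^{**}$, and the normal extension of any representation $\pi\rtimes u$ maps it to $p_\pi$.

\begin{lemma}\label{lemma:bary}
Let $(\varphi_t)$ be a weak$^*$ measurable family of positive contractive functionals on $B$ over a finite measure space $(T,\nu)$, and let $\varphi=\int\varphi_t\,d\nu$. Then $\varphi(b)=\int\varphi_t(b)\,d\nu$ also holds for $b=z_L$ and for $b=p_{\mathrm{u}}(S)$, where $L$ is an ideal of $B$ and $S\subseteq X$ is Borel.
\end{lemma}

\begin{proof}
The elements $b\in B^{**}$ for which $t\mapsto\varphi_t(b)$ is measurable and the formula holds form a subspace containing $B$. By dominated convergence it is closed under weak$^*$ limits of sequences. Using sequential approximate units we see that it contains every $z_L$, then $M(B)$, and then every $p_{\mathrm{u}}(U_J)$. Dynkin's lemma gives the claim for all Borel sets.
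\end{proof}

\subsection{Exact groups}

The group $G$ is \emph{exact} if for every $G$-$C^*$-algebra $C$ and every invariant ideal $J$, the kernel of $C\rtimes_rG\to (C/J)\rtimes_rG$ is $J\rtimes_rG$. Exactness passes to closed subgroups \cite{KW2}.

An action of $G$ on a compact space $Y$ is \emph{amenable} if there is a sequence of weak$^*$ continuous maps $Y\ni y\mapsto m_i^y\in\Prob(G)$ such that
\begin{equation}\label{eq:amenable}
\|g\,m_i^y-m_i^{gy}\|_1\longrightarrow 0
\end{equation}
uniformly on compact subsets of $G\times Y$. Every closed subgroup $H$ then acts amenably on $Y$, and the full and reduced crossed products of $A\otimes C(Y)$ by $H$ coincide \cite{AD}.

\begin{prop}[{\cite[Theorem A]{BCL}}]\label{prop:BCL}
A second-countable locally compact group is exact if and only if it has an amenable action on a compact Hausdorff space $Y$.
\end{prop}

We may take $Y$ to be metrizable, since the functions $y\mapsto m_i^y(f)$, $f\in C_c(G)$, lie in a separable invariant unital $C^*$-subalgebra of $C(Y)$.

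\begin{lemma}\label{lemma:dilation}
Let $Y$ be a compact metrizable $G$-space and let $\pi\rtimes u$ be a representation of $B$ on a separable space $\Hi$. Then $\pi\rtimes u$ is a subrepresentation of a representation $\wt\pi\rtimes\wt u$ of $B$ on a separable space $\wt\Hi$, which carries a covariant projection-valued measure $\wt p$ on $X\times Y$ commuting with $\wt\pi(A)$ and satisfying $\wt p(S\times Y)=p_{\wt\pi}(S)$.
\end{lemma}

\begin{proof}
The algebra $B$ is a nondegenerate subalgebra of the separable $C^*$-algebra $(A\otimes C(Y))\rtimes_rG$. Extend $\pi\rtimes u$ to a representation of the latter on a larger separable space \cite[2.10.2]{Dixmier}, and let $\wt\pi\rtimes\wt u$ be its restriction to $B$. The spectral measure of $C(Y)$ commutes with $\wt\pi(A)$, and hence with $p_{\wt\pi}$. Since $X$ and $Y$ are standard Borel spaces, the two measures have a product $\wt p$.
\end{proof}

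\subsection{Borel equivalence relations}

We fix a dense sequence $g_0,g_1,\dots$ in $G$ in which $g_0$ is the identity.

\begin{prop}[\cite{Kechris92}]\label{prop:kechris}
For every Borel action of $G$ on a standard Borel space there are a Borel set $T$ meeting every orbit and a neighborhood $U$ of the identity such that $Ut\cap T=\{t\}$ for all $t\in T$.
\end{prop}

We use such a section to cut every orbit in $X$ into countably many pieces.

\begin{lemma}\label{lemma:tau}
There are a Borel set $T\subseteq X$, a Borel map $\tau\colon X\to T$ and a countable group $\Lambda$ of Borel automorphisms of $T$ such that
\begin{equation}\label{eq:tau}
\tau(Gx)=\{\tau(g_kx):k\geq0\}=\Lambda\tau(x)=T\cap Gx\qquad\text{for all }x\in X.
\end{equation}
\end{lemma}

\begin{proof}
Take $T$ and $U$ from Proposition \ref{prop:kechris}, and a compact neighborhood $V$ of the identity with $V^{-1}V\subseteq U$. The sets $Vt$, $t\in T$, are pairwise disjoint. Consequently each nonempty section over $X$ of the Borel set $\{(x,v)\in X\times V:v^{-1}x\in T\}$ is the intersection of $V$ with a coset of a stabilizer, and is compact. By \cite[Theorem 18.18]{KechrisBook}, the set $VT$ and the map $\tau_0\colon VT\to T$, $vt\mapsto t$, are Borel.

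If $t\in T\cap Gx$, then $\{g:gx\in Vt\}$ has nonempty interior and so contains some $g_k$. We may therefore put $\tau(x)=\tau_0(g_kx)$, with $k$ minimal such that $g_kx\in VT$. This map extends $\tau_0$, and the same observation gives $\tau(Gx)=\{\tau(g_kx):k\geq 0\}=T\cap Gx$. In particular the orbit relation restricts to a countable Borel equivalence relation on $T$. It is the orbit relation of a countable group $\Lambda$ by \cite[Theorem 1]{FM}.
\end{proof}

We keep $T$, $\tau$ and $\Lambda$ fixed from now on. When $G$ is discrete, one can take $T=X$ and let $\tau$ be the identity.

Finally, suppose that $\Lambda$ acts on a standard probability space $(\Omega,\nu)$ and preserves the null sets, and let $\R$ be the orbit relation. The algebra $L^\infty(\R)$ consists of the bounded Borel functions on $\R$, two of which are identified if they agree on $\{\omega\}\times\Lambda\omega$ for almost every $\omega$. Put $f^\lambda(\omega,\omega')=f(\lambda\omega,\omega')$. An \emph{invariant mean} is a positive unital linear map $\Psi\colon L^\infty(\R)\to L^\infty(\Omega)$ which commutes with multiplication by functions of the first variable and satisfies $\Psi(f^\lambda)=\Psi(f)\circ\lambda$ for $\lambda\in\Lambda$. This agrees with the definition in \cite{CFW}, because a partial transformation with graph in $\R$ is piecewise given by elements of $\Lambda$.

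\begin{prop}[{\cite[Theorem 10]{CFW}}]\label{prop:CFW}
If $\R$ has an invariant mean, then there are Borel subequivalence relations $\R_1\subseteq\R_2\subseteq\cdots$ of $\R$ with finite classes whose union agrees with $\R$ on an invariant conull set.
\end{prop}

\section{Primitive ideals of reduced crossed products}\label{sec:main}

Here is the precise form of our result. Its proof occupies the rest of the section.

\begin{thm}\label{thm:main}
For a second-countable locally compact group $G$ the following are equivalent.
\begin{enumerate}
\item[i)] $G$ is exact.
\item[ii)] For every action of $G$ on a separable $C^*$-algebra $A$, every primitive ideal of $A\rtimes_rG$ is induced from a stabilizer.
\end{enumerate}
In this case the data in Definition \ref{def:induced} can be chosen so that $\rho\rtimes v$ factors through $(A/P)\rtimes_rG_P$ and the induced representation is irreducible.
\end{thm}

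We first explain how to restrict a representation to a relation. Let $\Pi=\pi\rtimes u$ be a representation of $B$ on a separable space $\Hi$. Let $p$ be a covariant projection-valued measure on a standard Borel $G$-space $W$ which commutes with $\pi(A)$. For a Borel set $K\subseteq W\times W$ and $f\in C_c(G,A)$ define
\[
\Pi[K](f)=\int_G\pi(f(g))\,u_g\,p\bigl(\{w:(gw,w)\in K\}\bigr)\,dg .
\]
This is additive in $K$ and depends only on the intersection of $K$ with the orbit relation. It is an $A$-bimodule map in $f$. By covariance and a change of variables,
\begin{align}
p(S')\,\Pi[K](f)\,p(S)&=\Pi[K\cap(S'\times S)](f),\label{eq:cut}\\
u_h^*\,\Pi[K](\delta_hf\delta_k^*)\,u_k&=\Pi\bigl[\{(w',w):(hw',kw)\in K\}\bigr](f)\label{eq:move}
\end{align}
for Borel sets $S,S'\subseteq W$ and $h,k\in G$.

\begin{lemma}\label{lemma:pinch}
Let $\phi$ be a Borel map from $W$ to a standard Borel space $Z$, and let $K=\{(w',w):\phi(w')=\phi(w)\}$. Then $\Pi[K]$ extends to a completely positive map $\Pi_\phi$ on $B$ with $\|\Pi_\phi(b)\|\leq\|\Pi(b)\|$. Its range commutes with $p(\phi^{-1}S)$ for every Borel set $S\subseteq Z$.
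\end{lemma}

\begin{proof}
Choose finer and finer finite Borel partitions $\mathcal Q_n$ of $Z$ which together separate points, and let $K_n=\bigcup_{Q\in\mathcal Q_n}\phi^{-1}Q\times\phi^{-1}Q$. Then $K_n$ decreases to $K$. By \eqref{eq:cut} and dominated convergence,
\[
\sum_{Q\in\mathcal Q_n}p(\phi^{-1}Q)\,\Pi(f)\,p(\phi^{-1}Q)=\Pi[K_n](f)\longrightarrow\Pi[K](f)
\]
strongly. The left-hand side is a unital completely positive map applied to $\Pi(f)$, which proves the first claim. The second follows from \eqref{eq:cut}.
\end{proof}

The case that concerns us most is $W=X$, $p=p_\pi$ and $\phi=\tau$. If $G$ is discrete and $\tau$ is the identity, then
\[
\Pi_\tau(a\delta_g)=\pi(a)u_g\,p_\pi(\{x:gx=x\}),
\]
so $\Pi_\tau$ is the part of $\Pi$ that lives on the isotropy. The main step is to show that this part sees every ideal which $\Pi$ sees.

\begin{prop}\label{prop:detect}
Suppose that $G$ is exact. Let $\Pi$ be a representation of $B$ on a separable space $\Hi$, and let $L$ be an ideal of $B$. Then $\Pi(L)=\{0\}$ if and only if $\Pi_\tau(L)=\{0\}$.
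\end{prop}

\begin{proof}
One implication is contained in Lemma \ref{lemma:pinch}, so suppose that $\Pi_\tau(L)=\{0\}$. Let $Y$ be a compact metrizable amenable $G$-space, put $W=X\times Y$, and take $\wt\Pi=\wt\pi\rtimes\wt u$ and $\wt p$ from Lemma \ref{lemma:dilation}. Since $\wt\Hi$ is separable, there is a probability measure $\mu$ on $W$ with the same null sets as $\wt p$. It is quasi-invariant by covariance. For $w=(x,y)$ write $\tau(w)=\tau(x)$. As $\wt p(S\times Y)$ restricts to $p_\pi(S)$ on $\Hi$, we have
\begin{equation}\label{eq:vanish}
\wt\Pi_\tau(b)\xi=\Pi_\tau(b)\xi=0\qquad\text{for }b\in L,\ \xi\in\Hi .
\end{equation}

\emph{Step 1: dividing out the isotropy.}
Write $w\sim w'$ if $w'\in Gw$ and $\tau(w')=\tau(w)$. For $\lambda\in\Lambda$ define a Borel map $\hat\lambda\colon W\to W$ by $\hat\lambda(w)=g_kw$, where $k$ is minimal such that $\tau(g_kw)=\lambda\tau(w)$. Such a $k$ exists by \eqref{eq:tau}. These maps preserve $\sim$ and induce an action of $\Lambda$ on the set of $\sim$-classes. Since $\hat\lambda$ is piecewise given by countably many elements of $G$, we have $\hat\lambda_*\mu\ll\mu$.

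The $\sigma$-algebra of $\sim$-invariant Borel sets is countably generated modulo null sets. Choose a $\sim$-invariant Borel function $\beta\colon W\to[0,1]$ which generates it modulo null sets. Let $\Lambda$ act on $\Omega=T\times[0,1]^\Lambda$ by
\[
\lambda_0\bigl(t,(s_\lambda)_\lambda\bigr)=\bigl(\lambda_0t,(s_{\lambda\lambda_0})_\lambda\bigr),
\]
and define
\[
q\colon W\to\Omega,\qquad q(w)=\bigl(\tau(w),(\beta(\hat\lambda w))_\lambda\bigr).
\]
Then $q$ is Borel and $\sim$-invariant, and $q\circ\hat\lambda=\lambda\circ q$. By \eqref{eq:tau}, every point of $Gw$ is $\sim$-equivalent to some $\hat\lambda w$. Hence for all $w\in W$ and $w'\in Gw$ we have
\begin{gather}
q(Gw)=\{q(g_kw):k\geq 0\}=\Lambda q(w),\label{eq:q-orbit}\\
q(w')=q(w)\iff\tau(w')=\tau(w).\label{eq:q-sep}
\end{gather}
The measure $\nu=q_*\mu$ is quasi-invariant under $\Lambda$. Composition with $q$ identifies $L^\infty(\Omega,\nu)$ with the set of those elements of $L^\infty(W,\mu)$ which have a $\sim$-invariant Borel representative. Let $\R$ be the orbit relation of $\Lambda$ on $\Omega$.

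\emph{Step 2: $\R$ has an invariant mean.}
Take $(m_i)$ as in \eqref{eq:amenable}. For a bounded Borel function $f$ on $\R$ and $w=(x,y)$ put
\[
f_i(w)=\int_Gf\bigl(q(w),q(g^{-1}w)\bigr)\,dm_i^y(g).
\]
This makes sense by \eqref{eq:q-orbit}, and the class of $f_i$ in $L^\infty(W,\mu)$ depends only on the class of $f$ in $L^\infty(\R)$. If $h\in G$ and $\lambda\in\Lambda$ satisfy $q(hw)=\lambda q(w)$, then
\begin{equation}\label{eq:almost}
|f_i(hw)-(f^\lambda)_i(w)|\leq\sup|f|\cdot\|m_i^{hy}-h\,m_i^y\|_1\longrightarrow0 .
\end{equation}
Let $\Psi(f)\in L^\infty(W,\mu)$ be the weak$^*$ limit of $(f_i)$ along a fixed free ultrafilter. The map $\Psi$ is linear, positive and unital, and it commutes with multiplication by functions of the first variable.

We check that $\Psi(f)\in L^\infty(\Omega,\nu)$, and may assume that $f$ is real. By Mazur's theorem in $L^2(W,\mu)$, there are convex combinations $c_j$ of the functions $f_i$, $i\geq j$, which converge to $\Psi(f)$ almost everywhere. Taking $\lambda=1$ in \eqref{eq:almost} shows that $c_j(w')-c_j(w)\to0$ whenever $w'\sim w$. Thus $\limsup_jc_j$ is a $\sim$-invariant Borel representative of $\Psi(f)$.

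It also follows from \eqref{eq:almost} that $f_i\circ\hat\lambda-(f^\lambda)_i\to0$ boundedly and pointwise. Composition with $\hat\lambda$ is weak$^*$ continuous because $\hat\lambda_*\mu\ll\mu$. Therefore $\Psi(f^\lambda)=\Psi(f)\circ\lambda$ in $L^\infty(\Omega,\nu)$, and $\Psi$ is an invariant mean.

\emph{Step 3: recovering $\wt\Pi$ from $\wt\Pi_\tau$.}
Take $(\R_n)$ from Proposition \ref{prop:CFW}. Since $\R_n$ has finite classes, there is a Borel map $s_n\colon\Omega\to\Omega$ whose nonempty fibers are the $\R_n$-classes. Put $\phi_n=s_n\circ q$. For every $g\in G$ the sets $\{w:\phi_n(gw)=\phi_n(w)\}$ increase to a conull set. Dominated convergence gives
\begin{equation}\label{eq:converge}
\wt\Pi_{\phi_n}(b)\longrightarrow\wt\Pi(b)\quad\text{strongly}
\end{equation}
for $b\in C_c(G,A)$. As all the maps are contractive, this holds for every $b\in B$.

Fix $n$. For a finite tuple $\mathbf h=(h_1,\dots,h_r)$ of terms of the sequence $(g_k)$, let $S_{\mathbf h}$ be the Borel set of those $w'\in W$ for which $q(h_1w'),\dots,q(h_rw')$ lists the $\R_n$-class of $q(w')$ without repetition. By \eqref{eq:q-orbit}, these countably many sets cover $W$. Let $w'\in S_{\mathbf h}$ and $w\in Gw'$. By \eqref{eq:q-sep}, we have $\phi_n(w')=\phi_n(w)$ if and only if $\tau(h_jw')=\tau(w)$ for some $j$, and this $j$ is then unique. So \eqref{eq:cut} and \eqref{eq:move} give
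\[
\wt p(S_{\mathbf h})\,\wt\Pi_{\phi_n}(b)=\wt p(S_{\mathbf h})\sum_{j=1}^r\wt u_{h_j}^{\,*}\,\wt\Pi_\tau(\delta_{h_j}b)
\]
for $b\in C_c(G,A)$, and by continuity for $b\in B$.

Now let $b\in L$ and $\xi\in\Hi$. Since $\delta_{h_j}b\in L$, the right-hand side annihilates $\xi$ by \eqref{eq:vanish}. This holds for every $\mathbf h$, so $\wt\Pi_{\phi_n}(b)\xi=0$. By \eqref{eq:converge} we conclude that $\Pi(b)\xi=\wt\Pi(b)\xi=0$.
\end{proof}

We next prepare the passage to a single fiber of $\tau$. The following lemma will ensure that, for irreducible $\Pi$, almost all fibers see the same ideals. We also write $\Pi_\tau$ for the normal extension of this map to $B^{**}$.

\begin{lemma}\label{lemma:central}
Let $\Pi=\pi\rtimes u$ be a representation of $B$ on a separable space, and let $z$ be a central element of $B^{**}$. Then $\Pi_\tau(z)$ commutes with $\Pi(B)$, and $\Pi_\tau(bz)=\Pi_\tau(b)\Pi_\tau(z)$ for all $b\in B$.
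\end{lemma}

\begin{proof}
Write $p=p_\pi$ and fix $g\in G$. Since $\Pi_\tau$ is an $A$-bimodule map and $z$ is central, the three operators
\[
\Pi_\tau(z),\qquad u_g^*\Pi_\tau(z)u_g,\qquad c=u_g^*\Pi_\tau(\delta_gz)
\]
commute with $\pi(A)$. They therefore commute with $p$.

By \eqref{eq:tau} there is a Borel partition $(X_\lambda)_{\lambda\in\Lambda}$ of $X$ such that $\tau(gx)=\lambda\tau(x)$ for $x\in X_\lambda$. For $x,x'\in X_\lambda$ we have $\tau(gx')=\tau(gx)$ if and only if $\tau(x')=\tau(x)$. Hence \eqref{eq:cut} and \eqref{eq:move} give
\[
p(X_\lambda)\,u_g^*\Pi_\tau(\delta_gb\delta_g^*)u_g\,p(X_\lambda)=p(X_\lambda)\,\Pi_\tau(b)\,p(X_\lambda)
\]
for $b\in C_c(G,A)$, and by normality for $b\in B^{**}$. Taking $b=z$ and summing over $\lambda$ yields $u_g^*\Pi_\tau(z)u_g=\Pi_\tau(z)$. This proves the first claim.

Let $F_g=\{x:\tau(gx)=\tau(x)\}$. In the same way we obtain
\[
p(F_g)\,u_g^*\Pi_\tau(\delta_gb)=p(F_g)\,\Pi_\tau(b),\qquad b\in B^{**},
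\]
so $p(F_g)c=p(F_g)\Pi_\tau(z)$. For a Borel set $S\subseteq T$, both $c$ and $u_gc=\Pi_\tau(\delta_gz)$ commute with $p(\tau^{-1}S)$, whence $p(g^{-1}\tau^{-1}S)c=p(\tau^{-1}S)c$. As $S$ runs through a countable family separating the points of $T$, the symmetric differences of $g^{-1}\tau^{-1}S$ and $\tau^{-1}S$ have union $X\setminus F_g$. Thus $c=p(F_g)c$, and
\[
\Pi_\tau(\delta_gz)=u_g\,p(F_g)\,\Pi_\tau(z).
\]
For $f\in C_c(G,A)$ we have $fz=\int f(g)\delta_gz\,dg$ as a weak$^*$ integral in $B^{**}$. Applying $\Pi_\tau$ gives $\Pi_\tau(fz)=\Pi_\tau(f)\Pi_\tau(z)$, and the second claim follows by density.
\end{proof}

Representations that live on one orbit are handled by Mackey's classical argument. Only the last assertion of the next lemma requires exactness.

\begin{lemma}\label{lemma:mackey}
Let $\Pi=\pi\rtimes u$ be an irreducible representation of $B$ with $p_\pi(GP)=1$ for some $P\in X$. Then $\Pi$ is equivalent to $\Ind_{G_P}^G(\rho\rtimes v)$ for an irreducible covariant representation $(\rho,v)$ of $(A,G_P)$ with $\ker\rho=P$. If $G$ is exact, then $\rho\rtimes v$ factors through $(A/P)\rtimes_rG_P$.
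\end{lemma}

\begin{proof}
The injective Borel map $G/G_P\to X$ is a Borel isomorphism onto the Borel set $GP$. Hence $p_\pi$ turns $(\pi,u)$ into a covariant representation of $(A\otimes C_0(G/G_P),G)$ on the separable space $\Hi$. By Proposition \ref{prop:imprim} it is induced from an irreducible covariant representation $(\rho,v)$ of $(A,G_P)$.

For an ideal $J$ of $A$, the projection onto $\overline{\pi(J)\Hi}$ is the diagonal operator $p_\pi(U_J)$. So for almost every coset $sG_P$ we have $\rho(\alpha_s^{-1}(J))=\{0\}$ if and only if $J\subseteq sP$. Choose $s$ such that this holds for all $J$ with $U_J$ in a fixed countable base of $X$. Every ideal of $A$ is generated by the ideals of this form that it contains. Thus $\ker(\rho\circ\alpha_s^{-1})=sP$, that is, $\ker\rho=P$.

Suppose that $G$ is exact, and apply Lemma \ref{lemma:dilation} with an amenable $Y$. The range of $\wt p(GP\times Y)$ carries a covariant representation of $A\otimes C(Y)\otimes C_0(G/G_P)$, which is induced from a covariant representation $(\wt\rho,\wt v)$ of $(A\otimes C(Y),G_P)$. This range contains $\Hi$ as a subspace invariant under $A$, $C_0(G/G_P)$ and $G$. By Proposition \ref{prop:imprim}, $(\rho,v)$ is therefore a subrepresentation of $(\wt\rho|_A,\wt v)$. Since $G_P$ acts amenably on $Y$, the representation $\wt\rho\rtimes\wt v$ factors through the reduced crossed product. Hence $\rho\rtimes v$ factors through $A\rtimes_rG_P$. It vanishes on $P\rtimes_rG_P$, and $G_P$ is exact, so it factors through $(A/P)\rtimes_rG_P$.
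\end{proof}

All the pieces are now in place.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $G$ is exact, and let $I$ be the kernel of an irreducible representation $\Pi=\pi\rtimes u$ of $B$. Its Hilbert space $\Hi$ is separable.

Let $L$ be an ideal of $B$ which is not contained in $I$. By Proposition \ref{prop:detect} there is $b\in L$ with $\Pi_\tau(b)\neq0$. By Lemma \ref{lemma:central}, $\Pi_\tau(z_L)$ is a scalar and $\Pi_\tau(b)=\Pi_\tau(bz_L)=\Pi_\tau(b)\Pi_\tau(z_L)$. Together with Lemma \ref{lemma:pinch} this shows that
\begin{equation}\label{eq:zero-one}
\Pi_\tau(z_I)=0,\qquad\Pi_\tau(z_L)=1\quad\text{whenever }L\not\subseteq I .
\end{equation}
In particular $\Pi_\tau(1)=1$. Hence $\Pi_\tau(a)=\pi(a)$ for $a\in A$, and $\Pi_\tau\circ p_{\mathrm{u}}=p_\pi$ by normality. Since $\Prim B$ is second-countable, we can choose ideals $L_1,L_2,\dots$ not contained in $I$ such that every ideal not contained in $I$ contains one of them.

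Fix a unit vector $\xi\in\Hi$. For Borel sets $S\subseteq T$ define
\[
\nu(S)=\langle p_\pi(\tau^{-1}S)\xi,\xi\rangle,\qquad
\varphi_S(b)=\langle\Pi_\tau(b)\,p_\pi(\tau^{-1}S)\xi,\xi\rangle .
\]
By Lemma \ref{lemma:pinch}, $\varphi_S$ is a positive functional on $B$ of norm at most $\nu(S)$. Applying the Radon--Nikodym theorem on a countable dense $\mathbb Q[i]$-$*$-subalgebra of $B$, we obtain a measurable family $(\varphi_t)_{t\in T}$ of positive contractive functionals with $\varphi_S=\int_S\varphi_t\,d\nu$ for all $S$.

We have $\varphi_S(p_{\mathrm{u}}(\tau^{-1}S))=\nu(S)$. By Lemma \ref{lemma:bary} it follows that $\varphi_t(p_{\mathrm{u}}(\tau^{-1}S))=1$ for almost every $t\in S$. Letting $S$ run through a countable algebra of sets separating the points of $T$, we get $\varphi_t(p_{\mathrm{u}}(\tau^{-1}\{t\}))=1$ for almost every $t$. Recall that $\tau^{-1}\{t\}\subseteq Gt$. Combining this with \eqref{eq:zero-one} and Lemma \ref{lemma:bary}, we find a point $P\in T$ for which $\psi=\varphi_P$ satisfies
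\begin{equation}\label{eq:state}
\psi(z_I)=0,\qquad\psi(z_{L_m})=1\ \text{ for all }m,\qquad\psi(p_{\mathrm{u}}(GP))=1 .
\end{equation}

By Choquet's theorem, $\varphi_P$ is the barycenter of a probability measure on the extreme points of the quasi-state space of $B$, which are $0$ and the pure states. By Lemma \ref{lemma:bary} almost all of these satisfy \eqref{eq:state}. So \eqref{eq:state} holds for some pure state $\psi$. Let $\Pi'=\pi'\rtimes u'$ be its GNS representation. The kernel of $\Pi'$ contains $I$ and contains no $L_m$, so it equals $I$. The projection $p_{\pi'}(GP)$ is nonzero and commutes with $\Pi'(B)$, so it equals $1$. Lemma \ref{lemma:mackey} now gives ii), as well as the last statement of the theorem.

Conversely, suppose that $G$ is not exact. Then there are a $G$-$C^*$-algebra $C$, an invariant ideal $J$, and an element $b\in C\rtimes_rG$ which vanishes in $(C/J)\rtimes_rG$ but does not belong to $J\rtimes_rG$. We may assume that $C$ is separable. Indeed, $b$ lies in $C'\rtimes_rG$ for some separable invariant $C^*$-subalgebra $C'$, and $(C'/(C'\cap J))\rtimes_rG$ embeds in $(C/J)\rtimes_rG$.

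By Veech's theorem \cite{Veech}, $G$ acts freely on some compact space $Z_0$. Countably many of the open sets $\{(g,z):h(gz)\neq h(z)\}$, $h\in C(Z_0)$, cover the $\sigma$-compact space $(G\setminus\{1\})\times Z_0$. Hence $G$ acts freely on a metrizable quotient $Z$ of $Z_0$. Put $A=C\otimes C(Z)$ and $J'=J\otimes C(Z)$, so that $G$ acts freely on $\Prim A$, and regard $b$ as an element of $A\rtimes_rG$.

If $(a_n)$ is an approximate unit of $J$, then each of the conditions $b\in J\rtimes_rG$ and $b\in J'\rtimes_rG$ is equivalent to $a_nb\to b$. So $b\notin J'\rtimes_rG$, and there is a primitive ideal $I$ containing $J'\rtimes_rG$ but not $b$. Were $I$ induced from a stabilizer, it would be the kernel of a regular representation $\Ind_{\{1\}}^G\rho$, necessarily with $\rho(J')=\{0\}$. Such a representation factors through $(A/J')\rtimes_rG$ and therefore annihilates $b$. Thus ii) fails.
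\end{proof}

\section{Examples}\label{sec:examples}

We end with some situations in which Theorem \ref{thm:main} gives explicit information. A unitary representation is called \emph{tempered} if it is weakly contained in the regular representation.

\begin{exmp}[Transformation groups]\label{exmp:transformation}
Let an exact group $G$ act on a second-countable locally compact Hausdorff space $X$. For $x\in X$ and an irreducible tempered representation $v$ of $G_x$, the representation $\Ind_{G_x}^G(\ev_x\rtimes v)$ of $C_0(X)\rtimes_rG$ is irreducible, see \cite[Chapter 8]{Williams}. By Theorem \ref{thm:main}, the kernels of these representations are all the primitive ideals.

If $C^*_r(G_x)$ is simple, which includes the case of a trivial stabilizer, then $v$ is weakly equivalent to the regular representation of $G_x$. By induction in stages and exactness, the kernel is then $C_0(X\setminus\overline{Gx})\rtimes_rG$. If this happens at every point, then every ideal is the kernel of a regular representation, and so the ideals of $C_0(X)\rtimes_rG$ correspond to the invariant open subsets of $X$.
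\end{exmp}

For free actions the same reasoning works with noncommutative coefficients.

\begin{exmp}[Free actions]
Suppose that $G$ is exact and acts freely on $\Prim A$. By Theorem \ref{thm:main}, every ideal of $A\rtimes_rG$ is the kernel of a regular representation $\Ind_{\{1\}}^G\rho$. By exactness it equals $J\rtimes_rG$, where $J=\bigcap_g\alpha_g(\ker\rho)$. For discrete groups this is contained in \cite{Sierakowski}. Here $G$ may also be, for example, a semisimple Lie group.
\end{exmp}

Next we consider groups all of whose possible stabilizers are understood.

\begin{exmp}[Free groups]
Let a countable free group $F$ act on a space $X$ as in Example \ref{exmp:transformation}. Each stabilizer is trivial, infinite cyclic or non-abelian free, and in the last case its reduced $C^*$-algebra is simple \cite{Powers}. The primitive ideals of $C_0(X)\rtimes_rF$ are therefore the ideals $C_0(X\setminus\overline{Fx})\rtimes_rF$, where $F_x$ is not infinite cyclic, and the ideals $\ker\Ind_{F_x}^F(\ev_x\rtimes\chi)$, where $F_x\cong\Z$ and $\chi$ is a character of $F_x$.
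\end{exmp}

Through the Fourier transform, the theorem also applies to group $C^*$-algebras.

\begin{exmp}[Semidirect products]\label{exmp:semidirect}
Let an exact group $G$ act continuously by automorphisms on a second-countable locally compact abelian group $N$. Then $C^*_r(N\rtimes G)\cong C_0(\widehat N)\rtimes_rG$. Hence every irreducible tempered representation of $N\rtimes G$ is weakly equivalent to
\[
\Ind_{N\rtimes G_\chi}^{N\rtimes G}(\chi\otimes v)
\]
for some $\chi\in\widehat N$ and some irreducible tempered representation $v$ of $G_\chi$. This covers $\Z^n\rtimes \mathrm{SL}_n(\Z)$ for $n\geq2$, where the dual action is not amenable and its orbits are not all locally closed.
\end{exmp}

Our last example shows that exactness is needed even for group $C^*$-algebras. As in \cite{AO}, we view a wreath product as a shift.

\begin{exmp}[Wreath products]
Let $\Gamma$ be a countable group and let $D=\bigoplus_{\N}\Z/2\Z$. We claim that the conclusion of Example \ref{exmp:semidirect} holds for $D\wr\Gamma=(\bigoplus_\Gamma D)\rtimes\Gamma$ only if $\Gamma$ is exact.

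Suppose that $\Gamma$ is not exact. Then it does not have property A \cite{HR,Ozawa}, so by \cite{RW} there is an element $b\in\ell^\infty(\Gamma)\rtimes_r\Gamma$ outside $c_0(\Gamma)\rtimes_r\Gamma$ whose Fourier coefficients all lie in $c_0(\Gamma)$. Choose a separable invariant unital $C^*$-subalgebra $C(Z)\subseteq\ell^\infty(\Gamma)$, generated by projections and containing $c_0(\Gamma)$, such that $b\in C(Z)\rtimes_r\Gamma$. The space $Z$ embeds in the Cantor set $\widehat D$, and hence equivariantly in the shift $\widehat D^{\,\Gamma}$. This gives a surjection
\[
C^*_r(D\wr\Gamma)\cong C(\widehat D^{\,\Gamma})\rtimes_r\Gamma\longrightarrow C(Z)\rtimes_r\Gamma .
\]
Let $I_1$ be the preimage of $c_0(\Gamma)\rtimes_r\Gamma$, and let $I_2$ be the kernel of the further map onto $C(Z\setminus\Gamma)\rtimes_r\Gamma$. The element $b$ shows that $I_1\subsetneq I_2$. If a representation as in Example \ref{exmp:semidirect} vanishes on $I_1$, then $\chi\in Z\setminus\Gamma$, and since $v$ is tempered the representation vanishes on $I_2$. A primitive ideal containing $I_1$ but not $I_2$ therefore proves the claim.

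The image in $C(Z)\rtimes_r\Gamma$ of an element of $\ell^1(D\wr\Gamma)$ has an absolutely convergent Fourier series. Consequently $I_1$ and $I_2$ have the same intersection with $\ell^1(D\wr\Gamma)$. Austad and Thiel \cite{AT} asked whether the $\ell^1$-algebra of every discrete group separates the ideals of its reduced $C^*$-algebra, and we see that the answer is no.
\end{exmp}

\end{document}
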